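# Free vibrations of the nonlinear string for every period

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an odd polynomial of degree at least three. We prove that $u_{tt}-u_{xx}+f(u)=0$, with Dirichlet conditions on $(0,\pi)$, has infinitely many $T$-periodic weak solutions for every $T>0$. If $f'(0)=0$, we also obtain small solutions for every frequency in a one-sided neighbourhood of $1$. No arithmetic or non-degeneracy condition is imposed.

## 1. Introduction

We study time-periodic solutions of
$$u_{tt}-u_{xx}+f(u)=0,\qquad u(t,0)=u(t,\pi)=0. \tag{1}$$

### Known results

Rabinowitz [R] found nontrivial $T$-periodic solutions for monotone superlinear $f$ when $T/\pi$ is rational; see also [BCN, Br]. For irrational $T/\pi$, small divisors defeat the variational method.

For $f'(0)=0$, small solutions were constructed for a null set of strongly non-resonant frequencies by Bambusi–Paleari [BP] and Berti–Bolle [BB1]. Gentile–Mastropietro–Procesi [GMP] and Berti–Bolle [BB2, BB3, BB4] reached Cantor sets of frequencies of positive measure, under non-degeneracy or genericity hypotheses on $f$. For $f=u^3$, these results and scaling give almost every period. Recent computer-assisted proofs [FM1, FM2] treat particular rational frequencies.

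To my knowledge two questions have remained open, even for weak solutions and $f=u^3$. Does every period occur? Are there small solutions at the frequencies in the gaps of the Cantor sets? We answer both affirmatively.

### Results

A *solution* of (1) means a function that is odd and $2\pi$-periodic in $x$, belongs to $C(\mathbb R;L^q(0,\pi))$ for all $q<\infty$, and satisfies the equation in distributions. We write $\langle\cdot\rangle$ for the mean of a periodic function.

**Theorem 1.** *Let $f$ be a real odd polynomial of degree at least $3$. For every $T>0$, problem (1) has a sequence of $T$-periodic solutions whose $L^2$ norms tend to infinity. Every sufficiently small $T$ is the minimal period of a solution.*

**Theorem 2.** *Let $f(u)=f_pu^p+O(u^{p+2})$ be a real odd polynomial with $p\ge3$ and $f_p\neq0$. There is $\varepsilon_0>0$ such that, for every $\omega>0$ with $0<(\omega^2-1)/f_p\le\varepsilon_0$, problem (1) has a solution*
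$$u_\omega(t,x)=\Big(\frac{\omega^2-1}{f_p}\Big)^{1/(p-1)}U_\omega(\omega t,x)$$
*of minimal period $2\pi/\omega$. Uniformly in $\omega$, we have $\|U_\omega\|_{L^q(\mathbb T^2)}\le C_q$ and $\langle U_\omega\cos t\sin x\rangle\ge c>0$.*

*If $p=3$, the solutions can be chosen so that, in every $L^q$ with $q<\infty$,*
$$U_\omega\to U_*=\eta_*(x+t)+\eta_*(x-t)\qquad(\omega\to1).$$
*Here $\eta_*$ is the odd $2\pi$-periodic solution of $\eta''+3\langle\eta^2\rangle\eta+\eta^3=0$ that is positive on $(0,\pi)$.*

Up to normalization, $U_*$ is the profile from which the families of [BP, GMP, BB3] bifurcate.

The price for reaching all frequencies is regularity. The solutions of [GMP, BB3] are classical, whereas I do not prove that ours are bounded or have finite energy. They do lie in a uniqueness class for the Cauchy problem. Indeed, by d'Alembert's formula, the difference $w$ of two solutions with the same data satisfies $\|w(t)\|_\infty\le C\int_0^t\|w(s)\|_\infty ds$ locally in time.

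### Method

As in [BB2, BB3], the resonances are governed by the mean $\langle f'(u)\rangle$. We replace this mean by a free parameter $m$, which Wick-orders the nonlinearity. The equation then splits into weakly coupled oscillators, one for each continued-fraction convergent of $\omega$. Each oscillator can be solved by shooting, even at exact resonance, because its frequency depends on its amplitude.

It remains to make $m$ equal to the true mean. If this were impossible, a mod 2 degree would always allow us to put more mass into the oscillators. Ekeland's principle turns this into a contradiction.

## 2. Normalization

**Theorem 3.** *Let $3\le p\le d$ be odd. There is $\varepsilon_0>0$ with the following property. Let $0<|\varepsilon|\le\varepsilon_0$ and $\omega=\sqrt{1+\varepsilon}$. Let $g$ be an odd polynomial of degree at most $d$ whose coefficients are within $\varepsilon_0$ of those of $s^p$. Then*
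$$Du+g(u)=0,\qquad D=\varepsilon^{-1}(\omega^2\partial_t^2-\partial_x^2), \tag{2}$$
*has a distributional solution on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ that is even in $t$ and odd in $x$. Uniformly in $\varepsilon$ and $g$, it satisfies $\|u\|_q\le C_q$ for all $q<\infty$ and $\langle u\cos t\sin x\rangle\ge c>0$.*

**Theorem 3 implies Theorems 1 and 2**, apart from the limit $U_*$, which is treated in Section 8.

A solution $U$ from Theorem 3 is the sum of a continuous Duhamel integral and a free wave $F(x+t/\omega)+G(x-t/\omega)$ with $F,G\in L^q_{loc}$. Hence $U\in C(\mathbb R;L^q)$. Its minimal period is $2\pi$, since its first time harmonic is nonzero.

Given $\Omega>0$ and positive integers $n_1,n_2$, put
$$\omega=\frac{\Omega n_1}{n_2},\qquad A^{p-1}=\frac{n_2^2\varepsilon}{f_p},\qquad g(s)=\frac{f(As)}{f_pA^p}.$$
If $U$ solves (2), then $AU(n_1\Omega t,n_2x)$ solves (1).

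For Theorem 2 take $n_1=n_2=1$. Then $A\to0$ and $g\to s^p$ as $\omega\to1$.

For Theorem 1 let $f_pu^p$ be the top term of $f$, and let $\Omega=2\pi/T$. For each large $n_2$ choose $n_1$ so that $\varepsilon f_p>0$ and $\varepsilon_0/2\le|\varepsilon|\le\varepsilon_0$. Then $A\to\infty$ and $g\to s^p$. If $\Omega$ is large, we can meet these conditions with $n_1=1$ and $n_2$ large, which gives minimal period $T$. ∎

**Conventions.** The norm $\|\cdot\|$ is the sup norm. Put
$$\lambda_0=2^{-p-1},\qquad m_+=2^{p+1}.$$
Further constants depending only on $p$ are chosen in the order $\gamma,\Psi_0,m_-,\kappa,K$. Each is specified where it is needed. Constants written $C_p,c_p$ depend only on $p$ and $\gamma$.

We also fix $\vartheta\in(0,1/2]$, whose value matters only in Section 8. Constants in $\lesssim$ and $O(\cdot)$ may depend on $p,d,\vartheta$, and on the exponent or number of factors in an estimate. Finally, $o(1)$ tends to zero as $\varepsilon_0\to0$, uniformly in $\omega$, $g$, all indices and all the states and unknowns introduced below.

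## 3. A decomposition adapted to the continued fraction

For $k\in\mathbb Z^2$ put $\xi(k)=k_2+\omega k_1$ and $\zeta(k)=k_2-\omega k_1$. The operators $\partial_\pm=\partial_x\pm\omega\partial_t$ have symbols $i\xi$ and $i\zeta$, and $D=-\varepsilon^{-1}\partial_+\partial_-$.

Let $P_0=(0,1)$ if $\omega>1$ and $P_0=(1,0)$ if $\omega<1$. Let $P_1=(1,1)$ and
$$P_{i+1}=P_{i-1}+\lfloor\zeta_{i-1}/\zeta_i\rfloor P_i,\qquad \xi_i=|\xi(P_i)|,\quad\zeta_i=|\zeta(P_i)|.$$
For $i\ge1$ let $P_{-i}$ be the image of $P_i$ under $k_1\mapsto-k_1$. Thus $\xi_{-i}=\zeta_i$ for all $i$. If $\omega$ is rational, the algorithm stops at an index $L$ with $\zeta_L=0$. Indices then range over $[-L,L]$, and we set $\xi_{L+1}=\zeta_{-L-1}=\infty$.

Consecutive $P_i$ form a basis of $\mathbb Z^2$, and the signs of $\zeta(P_i)$ alternate for $i\ge0$. Also
$$\xi(k)\zeta(k')-\zeta(k)\xi(k')=2\omega\det(k,k').$$
Hence $\xi_{i+1}\zeta_i+\xi_i\zeta_{i+1}=2\omega$. The recursion gives $\xi_i\le\xi_{i+1}$ and $2\xi_i\le\xi_{i+2}$. Therefore
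$$\omega\le\xi_{i+1}\zeta_i\le2\omega,\qquad \xi_a\zeta_b\gtrsim2^{(a-b)/2}\quad(a>b). \tag{3}$$

**Lemma 1.** *Suppose $|\zeta(k)|<\zeta_{i-1}/2$. If $|\xi(k)|<\xi_{i+1}/2$, then $k\in\mathbb ZP_i$. If $|\xi(k)|<\xi_i/2$, then $k=0$.*

*Proof.* In the first case, (3) gives $|\det(k,P_i)|<1$. In the second, apply the first case to both $i$ and $i-1$. ∎

We call $\mathbb ZP_i$ *line $i$*. Functions with spectrum on it are functions of $\theta=P_i\cdot(t,x)$. On them $D=\mu_i\partial_\theta^2$, where
$$\mu_i=-\xi(P_i)\zeta(P_i)/\varepsilon,\qquad\mu_1=1,\qquad\beta_i:=|\varepsilon\mu_i|=\xi_i\zeta_i\le2\omega .$$

Fix a smooth even $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $c_0=1/(10(d+1))$ and define Fourier multipliers
$$E_a^+=\chi\Big(\frac{\xi}{c_0\xi_a}\Big),\qquad E_b^-=\chi\Big(\frac{\zeta}{c_0\zeta_b}\Big),\qquad\Delta_{ab}=(E^+_{a+1}-E^+_a)(E^-_{b-1}-E^-_b).$$
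In the rational case set $E^+_{-L}=E^-_L=0$.

The $E^\pm$ are convolutions along characteristics with dilates of one Schwartz kernel, so they are uniformly bounded on $L^\infty$. We also use Bohr's inequality: if the spectrum of $F$ lies in $\{|\xi|\ge X\}$, then $\|F\|\lesssim X^{-1}\|\partial_+F\|$. The same holds for $\zeta$ and $\partial_-$.

On functions of mean zero, $\sum_{a,b}\Delta_{ab}$ is the identity. On such functions, Lemma 1 gives $\Delta_{ab}=0$ for $a<b$, and
$$\Delta_{ii}=T_i:=E^+_{i+1}E^-_{i-1}=S_i\Pi_i .$$
Here $\Pi_i$ is the projection on line $i$, which is an averaging operator. The operator $S_i$ multiplies $e^{in\theta}$ by
$$\chi\big(n\xi_i/(c_0\xi_{i+1})\big)\,\chi\big(n\zeta_i/(c_0\zeta_{i-1})\big).$$
In particular $\Delta_{00}=0$.

Let $\tilde S_i$ be the same multiplier with $2c_0$ in place of $c_0$, so that $\tilde S_iS_i=S_i$. For $i\ge1$, (3) shows that $\xi_i/\xi_{i+1}$ and $\zeta_i/\zeta_{i-1}$ are comparable to $\beta_i$. Thus $S=S_i$ and $S=\tilde S_i$ are mollifiers at scale $\beta_i$:
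$$\|(SF)'\|\lesssim\beta_i^{-1}\|F\|,\qquad\|S(GF)-G\,SF\|\lesssim\beta_i\|G'\|\|F\|. \tag{4}$$
If $\beta_i=0$, both are the identity.

The next estimate is a quantitative form of the div–curl mechanism of Murat and Tartar.

**Lemma 2.** *For $i\ge1$ with $\beta_i>0$,*
$$\|(T_i(FG))'\|\lesssim\xi_i^{-1}\|\partial_+F\|\|G\|+\zeta_i^{-1}\|F\|\|\partial_-G\|.$$
*If $\beta_i=0$, then $\|(T_iF)'\|\le\xi_i^{-1}\|\partial_+F\|$.*

*Proof.* Let $F_0=E^+_{i+1}F$ and $G_0=E^-_{i-1}G$. By Bohr's inequality,
$$\|F-F_0\|\lesssim\beta_i\xi_i^{-1}\|\partial_+F\|,\qquad\|G-G_0\|\lesssim\beta_i\zeta_i^{-1}\|\partial_-G\|.$$
So (4) handles $FG-F_0G_0$.

Any frequency of $F_0$ or $G_0$ that contributes to $T_i(F_0G_0)$ has $|\xi|\le4c_0\xi_{i+1}$ and $|\zeta|\le4c_0\zeta_{i-1}$. It therefore lies on line $i$, and $T_i(F_0G_0)=S_i(\Pi_iF_0\,\Pi_iG_0)$. On that line $\partial_\theta=\xi_i^{-1}\partial_+=\pm\zeta_i^{-1}\partial_-$, so Leibniz's rule finishes the proof. If $\beta_i=0$, then $T_i=\Pi_i$ and the claim is immediate. ∎

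For $a\ge b$, an *atom with interval $[b,a]$* is a bounded function with spectrum in
$$\{|\xi|\le4c_0\xi_{a+1},\ |\zeta|\le4c_0\zeta_{b-1}\}.$$
We regard atoms as random variables on $\mathbb T^2$.

**Lemma 3.** *Consider $n$ atoms whose intervals fall into two groups separated by a gap. If $n\le d+1$, or if the gap exceeds a constant $G_n$, then the mean of their product factors over the two groups, and their joint cumulant vanishes.*

*Proof.* Let $i$ be the right end of the gap. Sums of frequencies from the left group have $|\xi|<\xi_i/2$. Sums from the right group have $|\zeta|<\zeta_{i-1}/2$. By Lemma 1, two such sums cancel only if both vanish. This gives factorization for every subfamily, and hence the vanishing of the cumulant. ∎

We use non-Gaussian Wick products (see [LM]):
$$:\!F_1\cdots F_r\!:\ =\partial_{t_1}\cdots\partial_{t_r}\Big|_{t=0}\ \frac{e^{\sum t_jF_j}}{\langle e^{\sum t_jF_j}\rangle}.$$
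Three facts follow directly from this definition.

- The Wick product is a universal linear combination of terms of one kind: a product of some of the factors, multiplied by means of products of the others.
- The mean $\langle F_0:\!F_1\cdots F_r\!:\rangle$ is the joint cumulant of $F_0,\dots,F_r$.
- We have $g(u)=\sum_rg_r:\!u^r\!:$, where $g_r=\langle g^{(r)}(u)\rangle/r!$.

If $u$ is odd under $(t,x)\mapsto(-t,-x)$, it follows that
$$N(u):=g(u)-\langle g'(u)\rangle u=\sum_{r\ge3,\ r\text{ odd}}g_r:\!u^r\!:.$$
We shall solve
$$Du+mu+N(u)=0 \tag{5}$$
and arrange that $\sigma:=m-\langle g'(u)\rangle$ vanishes. Then $u$ solves (2).

## 4. Unknowns and multilinear estimates

### States and labels

A line $i\ge1$ is *resonant* if $0<\mu_i\le2m_+$. Its *eigenvalues* are the numbers $\mu_in^2$, $n\ge1$. Put $k_{ii}=1$, and $k_{ij}=\vartheta2^{-|i-j|/16}$ for $i\ne j$.

A *state* is a pair $(m,w)$, with $w=(w_i)_{i\ge1}$, such that
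$$1<m_-\le m\le m_+,\qquad0\le w_i\le w_1=m-1,\qquad\Psi:=\sum w_i\le\Psi_0+m_+,$$
and such that the following condition holds. Set
$$\rho_i^2=\sup_jk_{ij}w_j,\qquad\tau_i=m-\rho_i^2\ge1.$$
Whenever $w_i>0$, we require that line $i$ be resonant, that $w_i=\rho_i^2$, and that $\tau_i$ be one of its eigenvalues. Such lines are *active*. The other resonant lines are *passive*.

Since $k_{jl}\ge k_{ij}k_{il}$, we have $\rho_j^2\ge k_{ij}\rho_i^2$. Put $\rho_{-i}=\rho_i$, $\rho_0=\rho_1$ and $\rho_{ab}=\min(\rho_a,\rho_b)$. Then
$$\rho_i\lesssim2^{|i-j|/32}\rho_j,\qquad\sum\rho_i^2\le C_p\Psi. \tag{6}$$

A *configuration* is a state together with a label for each resonant line:

- an active line has label $(n,+)$ or $(n,-)$, where $\tau_i=\mu_in^2$, and line $1$ has label $(1,+)$;
- a passive line has label $(n,0)$, where $n\ge1$ and $\mu_i(n-1)^2\le\tau_i\le\mu_in^2$.

The distance between states is $|m-m'|+\|w-w'\|_{\ell^1}$. Configurations *converge* if their states converge and each label is eventually equal to that of the limit. In that case $\rho$ converges in $\ell^2$.

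Each line has finitely many possible labels, and an active line has $w_i\ge k_{i1}(m_--1)$. Hence a sequence of configurations whose states are Cauchy has a convergent subsequence.

### The convex set

Fix a configuration. For each resonant line put $y_i^-=\rho_i^2/(4p)$ and $y_i^+=2\rho_i^2/\gamma$. Let $\mathcal C$ be the set of the following real data.

* For $a>b$, a function $u_{ab}$, odd under $(t,x)\mapsto(-t,-x)$, with spectrum in
$$c_0\xi_a\le|\xi|\le2c_0\xi_{a+1},\qquad c_0\zeta_b\le|\zeta|\le2c_0\zeta_{b-1}.$$
We require $u_{-b,-a}(t,x)=u_{ab}(-t,x)$ and
$$\|\partial_+\partial_-u_{ab}\|\le|\varepsilon|^{1/2}\rho_{ab}2^{(a-b)/8}.$$
* For $i\ge1$, an odd periodic function $\eta_i$ such that $u_{ii}=\eta_i(P_i\cdot(t,x))$ is an atom with interval $[i,i]$, and
$$\|\eta_i\|+|\mu_i|^{1/2}\|\eta_i'\|\le K\rho_i.$$
If $\mu_i=0$, replace $|\mu_i|^{1/2}$ by $1$. We set $u_{-i,-i}(t,x)=u_{ii}(-t,x)$ and $u_{00}=0$.
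* For each resonant line, a number $y_i$. It ranges over $[-y_i^+,y_i^+]$ for the label $(n,0)$, and over $\pm[y_i^-,y_i^+]$ for the label $(n,\pm)$.

Bohr's inequality, (3) and the identity $\xi_i\zeta_i=|\varepsilon\mu_i|$ give
$$\zeta_b\|\partial_+u_{ab}\|+\xi_a\|\partial_-u_{ab}\|\lesssim|\varepsilon|^{1/2}\rho_{ab}2^{(a-b)/8}\quad(a\ge b), \tag{7}$$
$$\|u_{ab}\|\lesssim|\varepsilon|^{1/2}\rho_{ab}2^{-3(a-b)/8}\quad(a>b). \tag{8}$$
In particular $\|u_{ab}\|\lesssim\varpi_{ab}:=\rho_{ab}2^{-(a-b)/8}$ for all $a\ge b$.

Each component ranges over a set that is compact in the sup norm. By (6) and (8), $\mathcal C$ is a compact convex subset of the Hilbert sum $\mathcal H$ of the corresponding $L^2$ spaces (with the stated symmetries) and real lines. Put
$$u=\sum_{a\ge b}u_{ab},\qquad u^\circ=\sum_iu_{ii},\qquad v_i=u^\circ-u_{ii}.$$
The function $u$ is even in $t$ and odd in $x$.

**Lemma 4.** *These series converge in every $L^q$, $q<\infty$, uniformly on $\mathcal C$. We have $\|u-u^\circ\|_q=o(1)$ and $\|u^\circ\|_q\le C_q$, with $C_q$ independent of $\vartheta$. Moreover*
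$$\|\Delta_{ab}N(u)\|\lesssim\rho_{ab}^32^{(a-b)/8}. \tag{9}$$

*Proof.* Fix $[b,a]$ and $r\ge1$. Consider the $r$-tuples of intervals whose union with $[b,a]$ has no gap longer than a fixed $G$. We claim that
$$\sum_{\text{tuples}}\ \prod_{j=1}^r\varpi_{a_jb_j}\lesssim\rho_{ab}^{\min(r,3)}2^{(a-b)/8}. \tag{10}$$
If a tuple has total length $l$, all its endpoints are within $l'=l+a-b+rG$ of both $a$ and $b$. There are $O((1+l')^{2r})$ such tuples. Apply (6) to at most three factors, and bound the other $\rho$'s by a constant. Each product is then $O(\rho_{ab}^{\min(r,3)}2^{3l'/32-l/8})$. Summing over $l$ proves (10).

By Lemma 3 and (10), each cumulant of order at least $2$ of a finite partial sum $\sum_{\mathcal F}u_{ab}$ is bounded by a constant times
$$\sum_{\mathcal F}\|u_{ab}\|\,\rho_{ab}2^{(a-b)/8}.$$
By (6) and (8), this series converges uniformly, and its off-diagonal part is $o(1)$. The atoms have mean zero, and moments are polynomials in cumulants. This proves the convergence and the estimate for $u-u^\circ$.

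In a nonzero cumulant of diagonal atoms, the indices are at bounded distance from each other. So the cumulants of $u^\circ$ are bounded in terms of $K$ and $\sum\rho_i^2$, independently of $\vartheta$.

Finally, expand $:\!u^r\!:$ in atoms and test against $\Delta_{ab}F$, for an arbitrary trigonometric polynomial $F$. By Lemma 3, only tuples whose union with $[b,a]$ is connected contribute to $\Delta_{ab}:\!u^r\!:$. Thus (10) gives (9). ∎

For $i\ge1$ define
$$h_i^0(s)=\sum_{r=3,5,\dots,p}\binom pr\langle v_i^{p-r}\rangle s^r .$$
Its coefficients are nonnegative, and the top one is $1$. When working on a single line we drop the index $i$.

**Lemma 5 (the equation on a line).** *For $i\ge1$,*
$$T_iN(u)=h^0(\eta)-\langle (h^0)'(\eta)\rangle\eta+V(\theta,\eta)+R(\theta),\qquad V(\theta,s)=\sum_{j=0}^dV_j(\theta)s^j,$$
*where*
$$\|V_j\|+\|V_j'\|=o(1)\rho^{\max(3-j,0)},\qquad\|R\|\lesssim|\varepsilon||\mu|^{1/2}\rho^3=o(\rho^3).$$
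*The function $R$ is odd, and $V(-\theta,-s)=-V(\theta,s)$. The $V_j$ and $R$ depend continuously, in the sup norm, on the point of $\mathcal C$.*

*Proof.* Expand in connected tuples as in Lemma 4. Note that $\beta\|\eta'\|\lesssim|\varepsilon||\mu|^{1/2}\rho$.

*Tuples containing only $u_{ii}$.* These contribute $S_i\sum_{r\ge3}g_rW_r(\eta)$, where $W_r$ is the polynomial with $W_r(\eta)=\,:\!\eta^r\!:$ given by the generating function. The coefficient of $s^j$ in $W_r$ is $O(\rho^{r-j})$. By (4), removing $S_i$ costs an error that we put in $R$.

By Lemma 4, $g_r=g_r^0+o(1)$, where $g_r^0=\binom pr\langle(u^\circ)^{p-r}\rangle$ for $r\le p$ and $g_r^0=0$ otherwise. We put the difference in $V$.

By Lemma 3, the moments of $u_{ii}$ and $v_i$ factor up to order $d+1$. The generating function then gives $\sum_rg_r^0W_r(s)=\langle(s+v_i)^p\rangle$. Hence $\sum_{r\ge3}g_r^0W_r(s)$ equals $h^0(s)$ plus a multiple of $s$. For $r\ge3$ we have $\langle W_r'(\eta)\rangle=r\langle W_{r-1}(\eta)\rangle=0$. So that multiple is $-\langle(h^0)'(\eta)\rangle s$.

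*The other tuples.* By connectedness, each contains an off-diagonal atom, which supplies a factor $|\varepsilon|^{1/2}$ by (8). Each resulting term is a product of means times $T_i(u_{ii}^jF)$, where $F$ is a possibly empty product of atoms other than $u_{ii}$. By (4),
$$T_i(u_{ii}^jF)=\eta^jT_iF+O(|\varepsilon||\mu|^{1/2}\rho^j\|F\|).$$
We put $T_iF$, multiplied by the means, in $V_j$. We put the error in $R$.

To differentiate $T_iF$, split its atoms into two groups. If $i-b\ge a-i$, then $b<i$ and $i-b\ge(a-b)/2$. So (3) and (7) give
$$\xi_i^{-1}\|\partial_+u_{ab}\|\lesssim|\varepsilon|^{1/2}\varpi_{ab}.$$
Otherwise $a-i>(a-b)/2$, and in the same way $\zeta_i^{-1}\|\partial_-u_{ab}\|\lesssim|\varepsilon|^{1/2}\varpi_{ab}$. This second group is empty if $\beta=0$. Lemma 2 now gives $\|(T_iF)'\|\lesssim|\varepsilon|^{1/2}\prod\varpi_{ab}$, with the product taken over the atoms of $F$.

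Sum over the atoms other than $u_{ii}$ using (10). The contribution of $:\!u^r\!:$ to $\|V_j\|+\|V_j'\|$ is $O(|\varepsilon|^{1/2}\rho^{\min(r-j,3)})$. Its contribution to $R$ is $O(|\varepsilon||\mu|^{1/2}\rho^3)$. Since $r\ge3$, the bounds follow.

The parity statement holds because $r$ is odd and odd products of atoms have mean zero. Continuity follows from uniform convergence. ∎

## 5. The fixed-point map

Let $h$ be $h^0$ with its cubic coefficient increased to $\kappa\in(0,1]$ if it is smaller than $\kappa$. On each line we freeze $h,V,R$ at the given point of $\mathcal C$ and solve
$$\mu\psi''+\lambda\psi+h(\psi)+V(\theta,\psi)+R=0, \tag{11}$$
where $\lambda\in[\lambda_0,m_+]$ is a truncation of $m-\langle h'(\eta)\rangle$. Section 6 shows that all truncations are inactive at the relevant fixed points.

### Non-resonant lines

Take $\lambda=\max(\lambda_0,m-\langle h'(\eta)\rangle)$. The operator $(\mu\partial_\theta^2+\lambda)^{-1}$ is uniformly bounded in the sup norm on odd periodic functions. This follows from the maximum principle if $\mu\le0$, and from Fourier series if $\mu>2m_+$.

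Apply the contraction principle in a ball whose radius is a small fixed multiple of $\rho$. It gives an odd periodic solution $\psi$ of (11), continuous in the data, with $\|\psi\|=o(\rho)$. The equation and interpolation give $|\mu|^{1/2}\|\psi'\|=o(\rho)$. If $\mu=0$, then $R=0$, and difference quotients in (11) give $\|\psi'\|=o(\rho)$.

### Resonant lines

We first choose $\gamma$. Consider the orbit of amplitude $1$ of
$$\ddot z+\lambda z+\sum_{r=3,5,\dots,p}b_rz^r=0,\qquad\lambda_0\le\lambda\le m_+,\quad b_r\ge0,\quad\sum b_r\le2m_+. \tag{12}$$
Its speed decreases strictly with $|z|$. So the time distribution of $|z|$ has a strictly increasing density on $(0,1)$, and $r\langle z^{r-1}\rangle>1$. By compactness there is $\gamma\in(0,1)$ such that, for all these equations,
$$r\langle z^{r-1}\rangle\ge1+\gamma\qquad(r=3,5,\dots,p). \tag{13}$$

Let $\Gamma\ge0$ be the point nearest to $\langle h'(\eta)\rangle$ in the interval
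$$J=\big[(1+\gamma)|y|-\rho^2/4,\ p|y|+\rho^2/4\big].$$
Put $\lambda=\max(\lambda_0,m-\Gamma)$. Define $\alpha\ge0$ by $h(\alpha)/\alpha=|y|$, with $\alpha=0$ if $y=0$. Then
$$\alpha^{p-1}\le|y|,\qquad\kappa\alpha^2\le|y|\lesssim\alpha^2. \tag{14}$$
Let $\mathcal U(s)=\lambda s^2/2+\int_0^sh$. Solve (11) with initial data
$$\psi(0)=0,\qquad\sqrt\mu\,\psi'(0)=\operatorname{sgn}(y)\sqrt{2\,\mathcal U(\alpha)}.$$
For $|y|\ge y^-/2$ define Prüfer variables by
$$\operatorname{sgn}(y)\,\big(\psi,\sqrt{\mu/\tau}\,\psi'\big)=\mathcal R\,(\sin\varphi,\cos\varphi),\qquad\varphi(0)=0.$$

**Lemma 6.** *The solution exists on $[0,\pi]$, and $\|\psi\|+\sqrt\mu\|\psi'\|\le C_p\alpha+o(\rho)$. For $|y|\ge y^-/2$, the radius $\mathcal R$ is comparable to $\rho$. Moreover:*

*(a) If $y^-/2\le|y|\le y^-$, then $\varphi(\pi)>\pi\sqrt{\tau/\mu}$.*

*(b) If $|y|=y^+$ and $\lambda=m-\Gamma$, then $\varphi(\pi)<\pi\sqrt{\tau/\mu}$.*

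*(c) If $\psi(\pi)=0$ and $\lambda=m-\Gamma$, then the mean of $h'(\psi)$ over $[0,\pi]$ lies in $J$, at distance at least $\rho^2/8$ from its ends. If also $|y|\ge y^-/2$, the mean of $\psi^2$ is at least $\alpha^2/4$.*

*Proof.* Let $\mathcal V(\theta,s)=\int_0^sV(\theta,s')\,ds'$. Then
$$\big(\tfrac12\mu\psi'^2+\mathcal U(\psi)+\mathcal V(\theta,\psi)\big)'=\partial_\theta\mathcal V-R\psi'.$$
As long as $|\psi|+\sqrt\mu|\psi'|\lesssim\rho$, Lemma 5 shows that $\mathcal V$, $\partial_\theta\mathcal V$ and $R\psi'$ are $o(\rho^4)$. A bootstrap therefore gives, on all of $[0,\pi]$,
$$\tfrac12\mu\psi'^2+\mathcal U(\psi)=\mathcal U(\alpha)+o(\rho^4). \tag{15}$$
This proves the first assertions. It also gives $0\le h(\psi)/\psi\le|y|+o(\rho^2)$.

For $|y|\ge y^-/2$ the angle satisfies
$$\sqrt{\tau\mu}\,\varphi'=\tau+\big(\lambda+h(\psi)/\psi-\tau\big)\sin^2\varphi+o(\rho^2). \tag{16}$$
Thus $\varphi'$ is comparable to $\mu^{-1/2}$. Since $\mu\le2m_+$, this implies $\int_0^\pi\sin^2\varphi\,d\theta\gtrsim1$.

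In case (a) we have $\Gamma\le\rho^2/2$, so the bracket in (16) is at least $\rho^2/2$. In case (b) the bracket is at most
$$\rho^2-\gamma y^++\rho^2/4+o(\rho^2)\le-\rho^2/2.$$
Integrating (16) proves (a) and (b).

For (c), note that $0\le h'(\psi)\le p\,h(\psi)/\psi\le p|y|+o(\rho^2)$. This settles the upper end of $J$, and also the lower end when $|y|<y^-/2$.

Now let $|y|\ge y^-/2$. We have $|y|\le\Gamma+\rho^2/4\le2m_+$. In the time variable $\theta/\sqrt\mu$, the function $z=\psi/\alpha$ solves (12) up to an error $o(1)$, with $\sum b_r=|y|$. By (15), its energy stays within $o(1)$ of that of the orbit of amplitude $1$. Between any two consecutive zeros, $z$ is therefore uniformly $o(1)$-close to a half-oscillation of that orbit. The interval $[0,\pi]$ is a union of such pieces. By (13), the mean of $h'(\psi)=\sum rb_rz^{r-1}$ is at least $(1+\gamma-o(1))|y|$, and the mean of $z^2$ is at least $1/4$. ∎

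We now define the *shooting function* $H$. For the label $(n,\pm)$, put
$$H=\operatorname{sgn}(y)\mathcal R(\pi)\arctan(n\pi-\varphi(\pi)).$$
For the label $(n,0)$, put $\chi_y=\chi(2y/y^-)$ and
$$H=\chi_y(-1)^{n+1}\psi(\pi)+(1-\chi_y)\operatorname{sgn}(y)\mathcal R(\pi)\sin\big(\min\{n\pi-\varphi(\pi),\pi/2\}\big).$$
These functions are continuous and $O(\rho)$. Lemma 6 and the conditions on labels give the following properties.

**(H1)** For the label $(n,0)$ and $|y|\le y^-$, $H$ has the sign of $(-1)^{n+1}\psi(\pi)$. For $|y|\ge y^-$, it vanishes exactly when $\varphi(\pi)/\pi$ is an integer $\ge n$. For the label $(n,\pm)$, it vanishes exactly when $\varphi(\pi)=n\pi$. In all cases $H=0$ implies $\psi(\pi)=0$.

**(H2)** If $\lambda=m-\Gamma$, then $H<0$ at the left end of the range of $y$, and $H>0$ at the right end.

### The map

Define $\Phi:\mathcal C\to\mathcal H$ by
$$u_{ab}\mapsto-D^{-1}\big(mu_{ab}+\Delta_{ab}N(u)\big)\ \ (a>b),\qquad\eta_i\mapsto\tilde S_i\psi_i^\circ,\qquad y_i\mapsto y_i-H_i .$$
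Here $\psi^\circ$ is the odd $2\pi$-periodic extension of $\psi(\theta)-\theta\psi(\pi)/\pi$ from $[0,\pi]$.

By (9), the new $u_{ab}$ satisfies $\|\partial_+\partial_-u_{ab}\|\lesssim|\varepsilon|\rho_{ab}2^{(a-b)/8}$. It therefore meets its constraint when $\varepsilon_0$ is small. By Lemma 6 and (14), the new $\eta_i$ meets its constraint if we take $K=C_p\kappa^{-1/2}$ with $C_p$ large enough. So only the $y_i$ can leave their ranges.

Put
$$\sigma^*=\min\Big\{\sigma,\ \inf_{i\text{ resonant}}(m-\Gamma_i-\lambda_0)\Big\}.$$
Extend $\Phi$ and $\sigma^*$ to $\mathcal H$ by composing with the nearest-point projection on $\mathcal C$. This projection acts componentwise.

All the series above have uniformly small tails when $\rho$ ranges over a compact subset of $\ell^2$, and $\Gamma_i=O(\rho_i^2)$. Hence $\Phi$ and $\sigma^*$ are jointly continuous in the point and the configuration. Along a convergent sequence of configurations, the ranges of the maps $\Phi$ lie in one compact set.

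## 6. Fixed points are solutions

**Proposition 7.** *A fixed point of $\Phi$ with $\sigma^*\ge0$ belongs to $\mathcal C$, and its function $u$ solves (5). Moreover*
$$m-\Gamma_i\ge2\lambda_0,\qquad m\le2^p+1,\qquad\Psi\le\Psi_0,\qquad\langle u\cos t\sin x\rangle\ge c>0 .$$
*In particular, a fixed point with $\sigma^*=0$ has $\sigma=0$ and gives the solution required in Theorem 3.*

*Proof.* **Step 1: the shooting conditions.** On resonant lines, $\sigma^*\ge0$ gives $\lambda=m-\Gamma$. The fixed-point equation reads $y=\bar y-H$, where $\bar y$ is the projection of $y$ on its range. By (H2), $y$ is interior and $H=0$. Thus $\psi(\pi)=0$.

By the parity in Lemma 5, $\psi$ extends to an odd periodic solution of (11). On all lines we then have $\eta=\tilde S\psi$, and (4) gives $\|\eta-\psi\|=o(\rho)$. On resonant lines, Lemma 6(c) now shows that $\Gamma=\langle h'(\eta)\rangle$.

**Step 2: the choice of $\Psi_0$ and $\kappa$.** Since $\sigma\ge0$, Lemmas 3 and 4 give
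$$m+o(1)\ge p\langle(u^\circ)^{p-1}\rangle=p\langle v_i^{p-1}\rangle+\langle(h_i^0)'(\eta_i)\rangle. \tag{17}$$
So the coefficients of each $h_i$ are at most $C_p$, and $\alpha_i^2\ge c_p|y_i|$. On an active line, Lemma 6(c) yields $\langle\eta_i^2\rangle\ge c_pw_i$. Summing and using (17) bounds $\Psi$ by a constant $C_p$. We take this constant as $\Psi_0$.

Each $v_i$ contains $u_{-1,-1}$, so $\langle v_i^2\rangle\ge c_p(m_--1)$. Hence the cubic coefficient of $h_i^0$ is at least $(c_p(m_--1))^{(p-3)/2}$. We take $\kappa\le1$ no larger than this number. Then $h_i=h_i^0$ for all $i$.

**Step 3: the last truncation.** The function $v_i$ contains $u_{-i,-i}$, which has the same distribution as $\eta_i$. Factorization gives $\langle\eta_i^j\rangle\le\langle v_i^j\rangle$ for even $j<p$. By Hölder's inequality,
$$\langle h_i'(\eta_i)\rangle\le2^{p-1}p\langle v_i^{p-1}\rangle.$$
Together with (17), this gives
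$$m-\langle h_i'(\eta_i)\rangle\ge2^{-p}m\ge2\lambda_0 . \tag{18}$$
Thus $\lambda=m-\langle h'(\eta)\rangle$ on every line.

**Step 4: the equation.** By Lemma 5 and (11),
$$\mu\psi''+m\eta+T_iN(u)=O(\|\psi-\eta\|).$$
Apply $1-\tilde S$. It annihilates $T_iN(u)$ and sends $\eta$ to $\tilde S(\psi-\eta)$. Hence $|\mu|\|(\psi-\eta)''\|\lesssim\|\psi-\eta\|$.

The spectrum of $\psi-\eta$ lies in $|n|\gtrsim1/\beta$. Bohr's inequality gives
$$\|\psi-\eta\|\lesssim\beta^2|\mu|^{-1}\|\psi-\eta\|\lesssim|\varepsilon|\,\|\psi-\eta\|.$$
So $\psi=\eta$. If $\mu=0$ this is automatic, because $\tilde S$ is the identity.

We have shown that $Du_{ab}+mu_{ab}+\Delta_{ab}N(u)=0$ for all $a\ge b$; the negative diagonal indices follow by reflection. Summing gives (5).

**Step 5: line 1.** Here $\mu=\tau=1$ and $\varphi(\pi)=\pi$. So (16) forces $\lambda\le1+o(1)$, and (18) gives $m\le2^p+1$.

The function $\eta_1$ is bounded and positive on $(0,\pi)$, and $\langle\eta_1^2\rangle\ge c_p(m_--1)$. Therefore
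$$\langle u\cos t\sin x\rangle=\langle\eta_1\sin\theta\rangle+o(1)\ge c.\qquad∎$$

## 7. Matching the mean

Call a configuration *regular* if $\Phi$ has no fixed point with $\sigma^*=0$. By Proposition 7, it suffices to find a configuration that is not regular.

For a regular configuration, let $\iota\in\mathbb Z/2$ be the Leray–Schauder degree mod 2 of $\mathrm{Id}-\Phi$ on the set $\{\sigma^*>0\}$, intersected with a large ball.

**Lemma 8.**

*(a) Regularity and the value of $\iota$ persist near a regular configuration.*

*(b) If $m_-$ is close enough to $1$, every configuration with $m=m_-$ and $w=(m_--1,0,0,\dots)$ is regular and has $\iota=1$.*

*(c) Let line $i$ have label $(n,0)$, and suppose $\tau_i=\mu_in^2$. Form three other configurations. In the first, change this label to $(n+1,0)$. In the other two, set $w_i=\rho_i^2$ and use the labels $(n,\pm)$. If all four are regular, then*
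$$\iota(n,0)=\iota(n+1,0)+\iota(n,+)+\iota(n,-).$$

We use (c) only when $\Psi\le\Psi_0$, so that the new pairs $(m,w)$ are states.

*Proof.* (a) Take configurations converging to the given one, and join their maps to its map by linear homotopies. By compactness and joint continuity, fixed points of these homotopies accumulate only at fixed points of the limit map. Near those points, the functions $\sigma^*$ are eventually nonzero and have the same sign. Homotopy invariance and excision give the claim.

(b) Here $\Gamma_i\le C_p(m_--1)$. At any fixed point, Lemma 6 and (14) give $\|\eta_i\|\le C_p\rho_i^{2/(p-1)}$, and the same bound holds on non-resonant lines. Since $\rho_i^2\le2^{-(i-1)/16}(m_--1)$, we obtain
$$\|u^\circ\|\le C_p(m_--1)^{1/(p-1)}.$$
These bounds do not involve $\kappa$ or $K$. Fix $m_-$ so close to $1$ that they force $\Gamma_i\le1/2$ and $p\|u^\circ\|^{p-1}\le1/2$. Then every fixed point has $\sigma^*>0$. The total degree is $1$ because $\Phi$ has relatively compact range.

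(c) Since $\rho_j^2\ge k_{ij}\rho_i^2$, activating line $i$ does not change $\rho$. So the four maps differ only in $H_i$ and in the range of $y_i$.

Consider the fixed points with $\sigma^*>0$. By (H1) and Lemma 6(a), those for $(n,0)$ are the disjoint union of those for the other three labels. These three sets are compact, and on each of them $y_i$ is interior to the relevant ranges.

Near the fixed points for $(n,\pm)$, the two shooting functions have the same sign. Near those for $(n+1,0)$, they have opposite signs. A linear homotopy identifies the local degrees, after reflecting one coordinate in the second case. A reflection does not change the degree mod 2, and additivity of the degree concludes the proof. ∎

**Proposition 9.** *Suppose some regular configuration with $m=m_0$ has $\iota=1$. Then some configuration with $m\ge m_0$ is not regular.*

*Proof.* Suppose that all configurations with $m\ge m_0$ are regular. Call a state with $m\ge m_0$ *good* if some labelling of it has $\iota=1$. By Lemma 8(a) and the compactness of labels, the good states form a nonempty complete metric space. By Proposition 7, they satisfy $m\le m_+-1$ and $\Psi\le\Psi_0$.

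The function $\Psi$ is bounded and continuous on this space. Ekeland's principle [E] therefore gives a good state $(m,w)$ such that no other good state satisfies
$$|m'-m|+\|w'-w\|_{\ell^1}\le2(\Psi'-\Psi). \tag{19}$$
We shall construct one that does.

Take a labelling of $(m,w)$ with $\iota=1$. Say that a passive line is *tied* if its label is $(n,0)$ and $\tau_i=\mu_in^2$. Activating a tied line gives a state satisfying (19), so both active labels have index $0$. By Lemma 8(c), changing the label to $(n+1,0)$ keeps $\iota=1$. Thus we can remove any finite set of ties.

**Case 1: outside a finite set of resonant lines, all eigenvalues stay at a fixed positive distance from $m$.** This includes rational $\omega$.

Since $\tau_i\to m$, only finitely many lines are active or tied. Remove all ties. Then $\mu_in_i^2-\tau_i$ has a positive lower bound over all passive lines, where $(n_i,0)$ is the label of line $i$.

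Add a small $s>0$ to $m$ and to each active $w_i$. The inequalities $w_i\ge k_{ij}w_j$ for active $i$ are preserved, so the result is a state. The active $\tau_i$ are unchanged, and each passive $\tau_i$ increases by an amount in $[0,s]$. The same labels are therefore allowed. By Lemma 8(a), the new state is good for small $s$.

If $\nu\ge1$ lines are active, the distance is $(\nu+1)s$ and the gain in $\Psi$ is $\nu s$. So (19) holds, a contradiction.

**Case 2: arbitrarily distant resonant lines have eigenvalues arbitrarily close to $m$.**

By Lemma 8(a) and the compactness of labels, there are $I_0\ge1$ and $\delta\in(0,1/2)$ with the following property. Take any labelling of $(m,w)$. Every configuration within distance $\delta$ that has the same labels on the lines $i\le I_0$ has the same index.

Remove the ties with $i\le I_0$. Choose $I_1>I_0$ so large that
$$\sum_{j>I_1}w_j<\frac\delta{100},\qquad k_{ij}m_+\le k_{i1}(m_--1)\quad(i\le I_0,\ j>I_1). \tag{20}$$
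Choose $s>0$ with $(I_1+1)s<\delta/100$, and with $s<\mu_in_i^2-\tau_i$ for every passive $i\le I_0$.

Next choose $\lceil\delta/(4s)\rceil$ distinct resonant lines $j>I_1$, each with an eigenvalue $e_j$ satisfying $|e_j-m|<s/3$. Take them so distant that $k_{ij}m_+<2s/3$ for all $i\le I_1$. Put $m'=m+s$ and
$$w_j'=\begin{cases}w_j+s&\text{if $j\le I_1$ is active},\\ m'-e_j\in(2s/3,\,4s/3)&\text{if $j$ is a chosen line},\\0&\text{otherwise.}\end{cases}$$

To see that this is a state, we check that $w_i'\ge k_{ij}w_j'$ whenever $w_i'>0$.

- If $i,j\le I_1$, the inequality is inherited from $w$.
- If $j\ne i$ is chosen, then $k_{ij}w_j'<2s/3<w_i'$, because $k_{ij}\le1/2$.
- If $i$ is chosen and $j\le I_1$, it holds because the chosen lines are distant.

By (20), lines beyond $I_1$ do not affect $\rho_i$ for $i\le I_0$. Hence $\tau_i\le\tau_i'\le\tau_i+s$ for those $i$, with $\tau_i'=\tau_i$ on active lines. The labels with $i\le I_0$ can therefore be kept. Choose any allowed labels on the other lines.

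The total mass $M$ of the chosen lines lies in $[\delta/6,\delta/2]$. The distance between the two states is at most $M+\delta/50\le\delta$, so the new state is good. The gain in $\Psi$ is at least $M-\delta/100$. So (19) holds, again a contradiction. ∎

Lemma 8(b) and Propositions 9 and 7 prove Theorem 3, with the $L^q$ bounds supplied by Lemma 4.

## 8. The cubic profile

Let $p=3$, so that $h(s)=s^3$. We prove the last assertion of Theorem 2.

**The limiting equation.** Let $\mathbf K$ and $\mathbf E$ be the complete elliptic integrals with parameter $z$, the squared modulus. Put $\Lambda=2\mathbf K/\pi$ and $e=\mathbf E/\mathbf K$. For $\lambda>0$, the solutions of $\eta''+\lambda\eta+\eta^3=0$ that vanish at $0$ and $\pi$ and are positive in between are
$$\eta_z=\sqrt{2z}\,\Lambda\operatorname{cn}\big(\Lambda(\theta-\pi/2)\big),\qquad\lambda=\Lambda^2(1-2z),\qquad0<z<\tfrac12.$$
They satisfy $\langle\eta_z^2\rangle=2\Lambda^2(e-1+z)$. Define
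$$\mathcal M(z)=\lambda+3\langle\eta_z^2\rangle=\Lambda^2(6e-5+4z),$$
$$\mathcal N(z)=\lambda-3\langle\eta_z^2\rangle=\Lambda^2(7-8z-6e).$$
The standard formulas for the derivatives of $\mathbf E$ and $\mathbf K$ give
$$e'=-\frac12-\frac{(e-1+z)^2}{2z(1-z)},\qquad e(0)=1.$$
Hence $0\le e-1+z\le z/2$, and then $-5/8\le e'\le-1/2$ on $(0,1/2]$.

It follows that $\mathcal M$ increases strictly from $\mathcal M(0)=1$. It also follows that $\mathcal N$ has exactly one zero $z_*\in(0,1/2)$, where it changes from positive to negative. Thus $\eta_*=\eta_{z_*}$. Put $m_*=\mathcal M(z_*)\in(1,m_+)$. We may assume that $m_-<m_*$.

**Fixed points with $\sigma=0$.** At such a point put $M'=2\sum_{i\ge2}\langle\eta_i^2\rangle$. Then
$$m=6\langle\eta_1^2\rangle+3M'+o(1),\qquad\lambda_1=m-3\langle\eta_1^2\rangle\ge2\lambda_0.$$
The function $\eta_1$ solves $\eta''+\lambda_1\eta+\eta^3=o(1)$. It is positive on $(0,\pi)$, and its amplitude is bounded above and below. By compactness there is $z$ with
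$$\|\eta_1-\eta_z\|=o(1),\qquad m=\mathcal M(z)+o(1),\qquad3M'=\mathcal N(z)+o(1). \tag{21}$$
Since $h=h^0$ when $p=3$, this derivation uses only $\sigma^*\ge0$, $\sigma=0$ and the fixed-point equations on line 1.

**Starting near $m_*$.** Fix a small $\delta>0$. Consider the states $w=(m-1,0,0,\dots)$ with $m_-\le m\le m_*-\delta$. On their sets $\mathcal C$ we have $M'\le C\vartheta$, and $\Gamma_i\le C\vartheta$ for $i\ge2$. Here $C$ does not depend on $\vartheta$.

Take $\vartheta$ small in terms of $\delta$, and then take $\varepsilon_0$ small. A fixed point with $\sigma^*=0$ would have $\sigma=0$, by these bounds and by (18) on line 1. The last relation in (21) would then give $\mathcal M(z)\ge m_*-\delta/2$. This contradicts the middle relation. So all these configurations are regular.

The same argument applies along the linear homotopy between the maps of two labellings of one such state, since only passive shooting functions change. Therefore $\iota$ does not depend on the labels. By Lemma 8(a) and the compactness of labels, it is locally constant in $m$. By Lemma 8(b), it equals $1$ up to $m=m_*-\delta$.

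**Conclusion.** Propositions 9 and 7 now give a solution of (2) with $m\ge m_*-\delta$. By (21),
$$\mathcal M(z)\ge m_*-\delta-o(1),\qquad\mathcal N(z)\ge-o(1).$$
As first $\varepsilon_0\to0$ and then $\delta\to0$, these inequalities force $z\to z_*$ and $M'\to0$. Hence $u\to U_*$ in $L^2$.

By Lemma 4, $\|u\|_q\le C_q+o(1)$ with $C_q$ independent of $\vartheta$. Interpolation and a diagonal choice $\delta=\delta(\omega)\to0$ give convergence in every $L^q$, $q<\infty$. This completes the proof of Theorem 2. ∎
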